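\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sn}{\mathbb S^n}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\sech}{\operatorname{sech}}

\title{\textbf{Uniform finiteness in the Nirenberg problem\\ with analytic curvature}}
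\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the conformal metrics on $\mathbb S^2$ with a prescribed positive real analytic Gauss curvature form finitely many connected components, and that the number of components is bounded uniformly in every compact analytic family of curvatures. No condition is placed on the critical points of the curvature, so solutions are allowed to blow up. The same holds for the prescribed $Q$-curvature equation of order $2\sigma$ on $\Sn$ whenever $n-2<2\sigma\le n$.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The finiteness problem}

Let $\Sn$, $n\ge2$, be the round unit sphere, with its volume element $\mathrm dx$ normalized to have total mass one. For $0<\sigma\le n/2$, let $P_\sigma$ be the conformally covariant operator which multiplies spherical harmonics of degree $j$ by $\Gamma(j+\frac n2+\sigma)/\Gamma(j+\frac n2-\sigma)$. Given a smooth function $K>0$, we ask how many solutions the equations
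\begin{align}
P_\sigma v&=P_\sigma(1)\,Kv^{p},\quad v>0,\quad p=\tfrac{n+2\sigma}{n-2\sigma}, &&\text{if }\sigma<n/2,\label{eq1}\\
P_\sigma v+(n-1)!&=(n-1)!\,Ke^{nv}, &&\text{if }\sigma=n/2,\label{eq2}
\end{align}
can have on $\Sn$. We denote by $\cS(K)$ the set of smooth solutions, with the $C^0$ topology. The number of connected components of a space $X$ is written $b_0(X)$. Put $m=(n-2\sigma)/2$. We use two standard facts (see \cite{Be,Br}).

\medskip
$\bullet$ For a M\"obius map $\varphi$, let $\varphi^*v=|\det \mathrm d\varphi|^{m/n}\,v\circ\varphi$ if $m>0$, and $\varphi^*v=v\circ\varphi+\frac1n\log|\det \mathrm d\varphi|$ if $m=0$. Then $v\in\cS(K)$ if and only if $\varphi^*v\in\cS(K\circ\varphi)$.

\medskip
$\bullet$ Let $G(r)=c\,r^{-m}$ if $m>0$ and $G(r)=c-\log r$ if $m=0$, and set
\[
\cG f(x)=\int_{\Sn}G(|x-x'|^2)f(x')\ud x',
\]
with $c$ chosen so that $\cG1=1$. Writing $\bar v$ for the mean of $v$, equations \eqref{eq1} and \eqref{eq2} are equivalent, respectively, to
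\begin{equation}\label{int}
v=\cG(Kv^p),\qquad\qquad v-\bar v=\cG(Ke^{nv})-1 .
\end{equation}
Continuous solutions of \eqref{int}, positive in the first case, are smooth. The eigenvalues of $\cG$ decrease strictly with the degree. The eigenvalue in degree one is $1/\nu$, where $\nu=p$ if $m>0$ and $\nu=n$ if $m=0$.

\medskip
Two questions arise. \emph{Can a real analytic $K$ have infinitely many isolated solutions? If not, is their number bounded when $K$ ranges over a compact analytic family, for instance over polynomials of a given degree with values in $[1,2]$?} These are the counterparts of Dulac's problem and of the existential form of Hilbert's 16th problem for limit cycles. The difficulty is the lack of compactness: already $\cS(1)$ is a copy of hyperbolic space, and solutions escape to infinity as $K$ varies.

\subsection{Geometric background and known results}

\noindent\textbf{(i) The Nirenberg problem ($n=2$, $\sigma=1$).} Here \eqref{eq2} reads $-\Delta v+1=Ke^{2v}$ and says that $e^{2v}g_{\mathbb S^2}$ has Gauss curvature $K$. Kazdan and Warner \cite{KW} found obstructions to solvability, and Chang and Yang \cite{CY87} gave sufficient conditions. Under the nondegeneracy condition
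\begin{equation}\label{nd}
|\nabla K|+|\Delta K|>0\quad\text{on }\mathbb S^2,
\end{equation}
a priori estimates were proved by Han \cite{Han} and Chang--Gursky--Yang \cite{CGY}. Anderson \cite{An} showed that the curvature map is a proper Fredholm map over this region and that $\cS(K)$ is finite for generic $K$ in it. He also showed that properness does not extend to any larger open set. Platt \cite{Pl} has recently proved nonuniqueness in an explicit example with computer assistance.

\medskip
\noindent\textbf{(ii) Scalar curvature and $Q$-curvature.} For $\sigma=1$ and $n\ge3$, equation \eqref{eq1} prescribes the scalar curvature. Existence and compactness under conditions on the critical points of $K$ are due to Bahri--Coron \cite{BC}, Chang--Gursky--Yang \cite{CGY}, Schoen--Zhang \cite{SZ} and Li \cite{Li}. Jin, Li and Xiong \cite{JLX} developed the blow up analysis for every $\sigma<n/2$ by working with the integral equation in \eqref{int}.

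\medskip
\noindent\textbf{(iii) Finiteness without compactness.} When $K$ is analytic and $\cS(K)$ is compact, $b_0(\cS(K))<\infty$ by a local Lyapunov--Schmidt reduction. At a blow up point this argument fails, because the reduced equations are not analytic in the scale $t$ of the bubble. On $\mathbb S^2$ they contain terms such as $t^2\log t$. For limit cycles, such terms are handled by the quasianalyticity theorem of Ilyashenko \cite{Il} (see also \cite{Sp}), and Roussarie \cite{Ro} obtained uniform bounds near a saddle loop. The closest work that we know is the recent preprint \cite{Tree}, which proves finiteness of the energy levels near a two-sphere bubble tree. We know of no finiteness theorem for \eqref{eq1} or \eqref{eq2} that covers degenerate $K$, or that is uniform across the loss of compactness.

\subsection{Main results}

We answer both questions in the range
\begin{equation}\label{range}
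n-2<2\sigma\le n .
\end{equation}
It contains the Gauss curvature on $\mathbb S^2$, the scalar curvature on $\mathbb S^3$, and the fourth order $Q$-curvature on $\mathbb S^4$ and $\mathbb S^5$.

\begin{thm}\label{main}
Assume \eqref{range}. Let $\Lambda\subset\R^d$ be compact and semialgebraic, and let $K_\lambda(x)$ be positive and real analytic in $(\lambda,x)$ on a neighborhood of $\Lambda\times\Sn$. Then there is an integer $N$ such that, for every affine subspace $E\subset\R^d$, the set
\[
\cZ_E=\{(\lambda,v):\ \lambda\in\Lambda\cap E,\ v\in\cS(K_\lambda)\}
\]
has at most $N$ connected components. In particular $b_0(\cS(K_\lambda))\le N$ for all $\lambda\in\Lambda$.
\end{thm}

If every $K_\lambda$ satisfies a condition such as \eqref{nd}, this follows from the known a priori estimates and the theory of analytic sets. The point of the theorem is that no such condition is needed.

\begin{cor}\label{cor1}
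Assume \eqref{range}, and let $K>0$ be real analytic. Then there are only finitely many isolated solutions. If all solutions are nondegenerate, then $\cS(K)$ is finite. If $\cS(K)$ is not compact, then one of its connected components is not compact.
\end{cor}

\begin{cor}\label{cor2}
Assume \eqref{range}. For all $\ell\in\mathbb N$ and $A>1$ there is $N=N(n,\sigma,\ell,A)$ with the following property. If $K_0,K_1$ are polynomials of degree at most $\ell$ with $1\le K_0,K_1\le A$ on $\Sn$, then
\begin{itemize}
\item[(i)] $b_0(\cS(K_0))\le N$, so $K_0$ has at most $N$ isolated solutions;
\item[(ii)] the set of $s\in[0,1]$ for which $(1-s)K_0+sK_1$ admits a solution is a union of at most $N$ points and intervals.
\end{itemize}
\end{cor}

Some restriction like \eqref{range} is necessary. For $\sigma=1$, $n\ge5$ and $K=2-x_{n+1}^2$, Wei and Yan \cite{WY} constructed solutions of arbitrarily large energy. Since $\cS(K)$ is locally a real analytic set of critical points, the energy is locally constant on it, and so $b_0(\cS(K))=\infty$. We do not treat the borderline case $2\sigma=n-2$, we do not claim that $\cS(K)$ is compact, and our $N$ is not effective.

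\medskip
The main idea is to make the scale $e^{-T}$ of the bubble complex. In the integral equation, this can be done by deforming the contour of integration inside the neck between the bubble and the rest of the sphere. The deformation costs a power of $|T|$, while the neck carries exponentially small mass. Hence $\im T$ may be as large as a power of $\re T$, which is the range that quasianalyticity requires.

In Section \ref{sec2} we reduce the problem near a bubble to $n+1$ equations, continue them in $T$, and expand them as $T\to\infty$. In Section \ref{sec3} we bound the number of components of the zero sets of such functions, uniformly in parameters. In Section \ref{sec4} we cover all solutions by finitely many of these zero sets. Condition \eqref{range} enters only there, through the one point blow up theorem of \cite{JLX}.

\section{Local analysis near a bubble}\label{sec2}

In this section $0<\sigma\le n/2$ is arbitrary.

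\subsection{Reduction to finitely many equations}

The reduction is of the type used in \cite{CY91,Li}. We write points of $\Sn$ as
\[
x=(\theta\sech s,\ \tanh s),\qquad s\in\R,\quad\theta\in\mathbb S^{n-1}.
\]
Then $y=e^s\theta$ and $z=e^{-s}\theta$ are stereographic coordinates centered at the south and north poles. Let $\delta_T$ be the M\"obius map $(s,\theta)\mapsto(s-T,\theta)$.

Fix $(\lambda_0,\xi_0)\in\Lambda\times\Sn$. For $\xi$ near $\xi_0$, choose rotations $R_\xi$ which depend analytically on $\xi$ and take the south pole to $\xi$. Using an analytic chart for $\xi$, put $a=(\lambda,\xi)\in\R^{d+n}$ and $a_0=(\lambda_0,\xi_0)$. Define
\[
\kappa(a,y)=K_\lambda(R_\xi x)/K_\lambda(\xi),\qquad k(s,\theta)=\kappa(a,e^{s-T}\theta).
\]
There is a complex ball $U$ centered at $a_0$ such that $\kappa$ extends to $U\times\Sn$, bounded and holomorphic in $a$, and also to a bounded holomorphic function on $U\times\{y\in\C^n:|y|<r_0\}$. Since $\kappa(a,0)=1$,
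\begin{equation}\label{kbound}
|k-1|\le C\min\{1,e^{s-T}\}.
\end{equation}

Define $w$ in terms of $v$ by
\begin{equation}\label{vw}
(R_\xi\delta_T)^*v=\begin{cases}K_\lambda(\xi)^{-1/(p-1)}(1+w),&m>0,\\ w-\frac1n\log K_\lambda(\xi),&m=0.\end{cases}
\end{equation}
Put $\varepsilon=0$ and $\cN(w)=(1+w)^p$ if $m>0$, and put $\varepsilon=1$ and $\cN(w)=e^{nw}$ if $m=0$. Then $v\in\cS(K_\lambda)$ if and only if $w-\varepsilon\bar w=\cG(k\cN(w))-1$. Let $\Pi$ be the orthogonal projection onto the spherical harmonics of degree one. We study the modified equation
\begin{equation}\label{mod}
w-\varepsilon\bar w+\Pi w=\cG(k\cN(w))-1 .
\end{equation}

\begin{lem}\label{red}
There are $\eta,c,R>0$ such that, for $a\in U$ and real $T>R$, equation \eqref{mod} has a unique solution with $\|w\|_\infty\le\eta$. It satisfies $\|w\|_\infty\le Ce^{-cT}$. As an element of $C^0(\Sn)$, it is continuous in $(a,T)$ and holomorphic in $a$, and it is real when $a$ is real.
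\end{lem}

\begin{proof}
Let $\cL w=w-\varepsilon\bar w+\Pi w-\nu\cG w$. Its eigenvalue is $1-\varepsilon-\nu\ne0$ in degree zero, $1$ in degree one, and positive in higher degrees. Being a compact perturbation of the identity, $\cL$ is invertible on $C^0$ and on $L^q$, $2\le q\le\infty$. Since $\cG1=1$, equation \eqref{mod} is equivalent to
\begin{equation}\label{fix}
w=\cL^{-1}\cG\big[(k-1)\cN(w)+\cN(w)-1-\nu w\big].
\end{equation}
By \eqref{kbound} and H\"older's inequality, $\|\cG((k-1)f)\|_\infty\le Ce^{-cT}\|f\|_\infty$. Also $\cN(w)-1-\nu w=O(|w|^2)$. The lemma now follows from the contraction principle.
\end{proof}

With this $w$, define
\[
\Phi(a,T)=\int_{\Sn}w(x)\,x\ud x\in\C^{n+1}.
\]
If $a$ is real and $\Phi(a,T)=0$, then $\Pi w=0$, and \eqref{vw} defines an element of $\cS(K_\lambda)$.

\subsection{Continuation in the scale parameter}

For $A>1$ let
\[
\Omega_A(R)=\{T\in\C:\ \re T>R,\ |\im T|<(\re T)^A\}.
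\]

\begin{prop}\label{cont}
For large $R$, the map $\Phi$ extends to a bounded holomorphic map on $U\times\Omega_3(R)$.
\end{prop}

\begin{proof}
Fix a large real number $T_0$, put $M=T_0^3$, and let
\[
V=\{T:\ |\re T-T_0|<1,\ |\im T|<(T_0+1)^3\}.
\]
Constants below do not depend on $T_0$. Take a smooth function $\chi$ with $\chi=0$ for $s\le T_0/3$, $\chi=1$ for $s\ge T_0/2$, and $0\le\chi'\le12/T_0$. For $T\in V$ set
\[
\tau(s)=s+(T-T_0)\chi(s).
\]
Then $|\re\tau-s|\le1$, $\re\tau'\ge1/2$, $|\tau'|\le M$ and $|\im\tau|\le2M$. We replace $s$ by $\tau(s)$ in every term of \eqref{mod}.

\medskip
Step 1. \emph{The coefficient.} Let $k^\tau=\kappa(a,e^{\tau-T}\theta)$. If $s\ge T_0/2$, then $\tau-T=s-T_0$ is real. If $s\le T_0/2$, then $|e^{\tau-T}|<r_0$. So $k^\tau$ is well defined and holomorphic in $(a,T)$, and it satisfies \eqref{kbound} with $T_0$ in place of $T$.

\medskip
Step 2. \emph{The kernel.} Consider two points with $s>s'$, and let $\gamma\in[0,\pi]$ be the angle between $\theta$ and $\theta'$. Put $\zeta=e^{-\tau(s)}$, $\zeta'=e^{-\tau(s')}$ and $\omega(\zeta)=2/(1+\zeta^2)$. The squared distance $|x-x'|^2$ is replaced by the symmetric function $D$ defined by
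\[
\log D=\log\omega(\zeta)+\log\omega(\zeta')-2\tau(s')+\sum_\pm\log\big(1-e^{-(\tau(s)-\tau(s'))\pm i\gamma}\big).
\]
Each of $\zeta,\zeta'$ is either positive or of small modulus, and $\re(\tau(s)-\tau(s'))>0$. So we may use principal branches, and $G(D)$ is holomorphic in $T$. For $T=T_0$ we recover $D_0=|x-x'|^2$.

For $u\ge0$, the number $|1-e^{-u+i\phi}|$ is comparable to $\min\{1,u+\operatorname{dist}(\phi,2\pi\mathbb Z)\}$. Moreover
\[
\re(\tau(s)-\tau(s'))\ge\tfrac12(s-s'),\qquad|\tau(s)-\tau(s')|\le M(s-s').
\]
Separating the cases $\gamma\le2M(s-s')$ and $\gamma>2M(s-s')$, we find that $|1-e^{-(\tau(s)-\tau(s'))\pm i\gamma}|$ is within a factor $CM$ of $\min\{1,s-s'+\gamma\}$. Hence $(CM)^{-2}\le|D|/D_0\le(CM)^2$. Also $|\im\log D|\le CM$. Therefore
\begin{equation}\label{kern}
|G(D)|\le CM^{n}\big(1+|G(D_0)|\big).
\end{equation}
If one of the two points lies in $\{s\le T_0/6\}$, more is true. Either the other lies in $\{s\le T_0/3\}$ and $D=D_0$, or $|\zeta|+|\zeta/\zeta'|\le Ce^{-T_0/6}$. In both cases
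\begin{equation}\label{kern2}
|\log D-\log D_0|\le Ce^{-T_0/6}.
\end{equation}

\medskip
Step 3. \emph{The deformed equation.} The volume element is multiplied by $J=\tau'\cosh^ns/\cosh^n\tau$. We have $|J|\le CM$, and $J=1$ for $s\le T_0/3$. Define
\[
\cG^\tau f=\int_{\Sn}G(D)\,fJ\ud x'.
\]
The integral of $1+|G(D_0)|$ over the cap $\{s'>T_0/6\}$ is $O(e^{-cT_0})$, uniformly in $x$. Using \eqref{kern} on this cap and \eqref{kern2} outside it, we obtain
\[
\|\cG^\tau-\cG\|_{L^\infty\to L^\infty}\le CM^{n+1}e^{-cT_0}+Ce^{-T_0/6}.
\]
The right side tends to zero as $T_0\to\infty$. The coordinate functions are replaced by $x^\tau=(\theta\sech\tau,\tanh\tau)$, and $|x^\tau-x|\le Ce^{-T_0/3}$. So the deformed mean value and the deformed $\Pi$ also converge to the original operators in norm.

It follows that the contraction argument of Lemma \ref{red} applies to the deformed equation. It gives a unique solution $w^\tau$ with $\|w^\tau\|_\infty\le\eta$, and $w^\tau$ is holomorphic in $(a,T)\in U\times V$. Thus $\int w^\tau x^\tau J\ud x$ is holomorphic on $U\times V$, with a bound independent of $T_0$.

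For real $T\in V$, the map $s\mapsto\tau(s)$ is a diffeomorphism of $\R$. By a change of variables and uniqueness, $w^\tau(s,\theta)=w(\tau(s),\theta)$, and the last integral equals $\Phi(a,T)$. By the identity theorem, the extensions obtained from different $T_0$ agree on the overlaps of the rectangles $V$. These rectangles cover $\Omega_3(R)$.
\end{proof}

\subsection{Expansions of Riesz and logarithmic potentials}

A \emph{monomial} on $\R^n\setminus\{0\}$ is a function $|z|^\alpha(\log|z|)^jb(z/|z|)$ with $\alpha\in\R$, $j\ge0$ an integer, and $b$ bounded and measurable. We call $\alpha$ its exponent. A function has an \emph{expansion at $0$} if, for every $N$, it equals a finite sum of monomials plus $O(|z|^N)$ near $0$. Expansions at $\infty$ are defined in the same way, with error $O(|z|^{-N})$. Let $B$ be the unit ball of $\R^n$, and put
\[
If(z)=\int_{\R^n}G(|z-z'|^2)f(z')\ud z',\qquad\tilde If(z)=\int_{\R^n}H(z,z')f(z')\ud z',
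\]
where $H(z,z')=G(|z-z'|^2)-G(|z'|^2)$. The kernel $H$ is homogeneous of degree $2\sigma-n$, also when $m=0$.

\begin{lem}\label{pot}
Let $f$ be locally bounded on $\R^n\setminus\{0\}$. Suppose that $f=O(|z|^{-\beta})$ at $0$ for some $\beta<2\sigma$, and that $f=O(|z|^{-2\sigma}(\log|z|)^J)$ at $\infty$. Then $\tilde If$ is locally bounded on $\R^n$, and:
\begin{itemize}
\item[(i)] if near $0$ the function $f$ is a finite sum of monomials plus $O(|z|^N)$, $N\ge0$, then $\tilde If$ is a finite sum of monomials plus $O(|z|^{N+\sigma})$;
\item[(ii)] if $f$ has an expansion at $\infty$, then so does $\tilde If$, with exponents at most $0$.
\end{itemize}
\end{lem}

\begin{proof}
For $|z'|\ge2|z|$ we have the convergent series
\begin{equation}\label{series}
H(z,z')=\sum_{l\ge1}|z|^l|z'|^{-2m-l}C_l(\theta\cdot\theta'),
\end{equation}
where $\theta=z/|z|$, $\theta'=z'/|z'|$, and $\sup|C_l|$ grows polynomially in $l$. Local boundedness follows from this and from $2m+\beta<n$.

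(i) The part of $f$ outside $B$ contributes a function which is smooth near $0$. For a monomial restricted to $B$, with exponent $\alpha>-2\sigma$, the substitution $z'=|z|Y$ gives
\begin{equation}\label{scale}
|z|^{\alpha+2\sigma}\int_{|Y|<1/|z|}H(\theta,Y)\,|Y|^\alpha(\log|z|+\log|Y|)^j\,b(Y/|Y|)\ud Y .
\end{equation}
The region $|Y|<2$ yields finitely many monomials. On $|Y|>2$ we integrate \eqref{series} term by term. This yields finitely many monomials of exponent $\alpha+2\sigma$ and a convergent series of monomials with exponents $l=1,2,\dots$. For the remainder $O(|z'|^N)$, subtract from $H$ the terms of \eqref{series} with $l<N+2\sigma$. Their integrals converge and give monomials. Splitting the rest at $|z'|=2|z|$ bounds it by $C|z|^{N+2\sigma}|\log|z||$.

(ii) For a monomial restricted to $B^c$, with $\alpha\le-2\sigma$, we have \eqref{scale} with the domain $|Y|>1/|z|$. On $|Y|<1/2$,
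\[
H(\theta,Y)=G(1)-G(|Y|^2)+\sum_{l\ge1}|Y|^lC_l(\theta\cdot Y/|Y|).
\]
Termwise integration gives an expansion with the exponents $\alpha+2\sigma$, $0$ and $-2m-l$, $l\ge0$. What remains of $f$ is $O(|z'|^{-N})$ at $\infty$, with $N>n$ as large as we wish. For this part, expand $G(|z-z'|^2)$ in $z'$ through the orders $l<N-n$ and split the error at $|z'|=|z|/2$. The result is a finite sum of monomials with exponents at most $0$, plus $O(|z|^{2\sigma-N}\log|z|)$.
\end{proof}

We now identify $\Sn$ with $\R^n\cup\{\infty\}$ by the coordinate $z$. With $\omega=2/(1+|z|^2)$, the measure $\mathrm dx$ is a constant multiple of $\omega^n\mathrm dz$, and $|x-x'|^2=\omega(z)\omega(z')|z-z'|^2$. Hence, for $f$ supported in $B$,
\begin{equation}\label{GI}
\cG f=c'\,\omega^{-m}I(\omega^{n-m}f)+\mathcal Rf\quad\text{in }2B.
\end{equation}
Here $\mathcal R=0$ if $m>0$. If $m=0$, then $\mathcal R$ has rank two and a smooth kernel.

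Among the functions bounded by $C(1+|\log|z||)^J$ for some $C$ and $J$, let $\cI$ be those with an expansion at $0$, and $\cO$ those with an expansion at $\infty$. Both are algebras. The exponents of the expansion are $\ge0$ for $\cI$ and $\le0$ for $\cO$. By \eqref{GI} and Lemma \ref{pot}(i), $\cG$ maps $\cI$ into itself.

\subsection{Asymptotic expansion of the reduced equations}

Put $t=e^{-T}$, with $T$ real. For $\gamma\ge0$, the families
\[
t^\gamma(\log t)^jg(z)\quad(g\in\cI),\qquad\qquad t^\gamma(\log t)^jh(z/t)\quad(h\in\cO)
\]
are called \emph{inner} and \emph{outer terms} of order $\gamma$. They are $O(t^\gamma|\log t|^J)$ in $L^q(\Sn)$ for some $J$ and every $q<\infty$. Let $\cP$ be the set of families $f_t$ which, for every $N$ and every $q<\infty$, differ from a finite sum of such terms by $O(t^N)$ in $L^q(\Sn)$. A \emph{scalar expansion} is an approximation to every order $O(t^N)$ by finite sums of the form $\sum c_{\gamma j}t^\gamma(\log t)^j$ with $\gamma\ge0$.

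Our functions may depend on further parameters, such as $a\in U$. In that case all bounds, all exponents and the number of terms are understood to be uniform in the parameters. The proof below respects this convention.

\begin{lem}\label{calc}
\begin{itemize}
\item[(a)] $\cP$ is an algebra.
\item[(b)] If $f\in\cP$, then $\int_{\Sn}f\ud x$ has a scalar expansion.
\item[(c)] $\cG\cP\subset\cP$. If $f$ is an outer term of order $\gamma$, then the outer terms approximating $\cG f$ can be taken of order at least $\gamma+2\sigma$.
\item[(d)] $\cL^{-1}\cP\subset\cP$.
\end{itemize}
\end{lem}

\begin{proof}
(a) By H\"older's inequality it suffices to treat a product $g(z)h(Z)$, where $Z=z/t$. Write $g=g_1+g_2$, where $g_1$ is $\one_B$ times a finite sum of monomials with exponents $\alpha\in[0,N]$, and $g_2=O(|z|^N)$ in $B$. Write $h=h_1+h_2$, where $h_1$ is $\one_{B^c}$ times a finite sum of monomials with exponents $-\beta\in[-N,0]$, and $h_2=O(|Z|^{-N})$ in $B^c$. We omit the angular and logarithmic factors, which are converted by $\log|z|=\log|Z|+\log t$.

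The product $g_2h_2$ is $O(t^N)$. Removing the cutoff in $g_1h_2$ costs $O(t^N)$ and leaves the outer terms $t^\alpha|Z|^\alpha h_2(Z)$. In the same way $g_2h_1$ gives the inner terms $t^\beta|z|^{-\beta}g_2(z)$. Finally, $g_1h_1$ is a sum of terms
\[
t^\beta|z|^{\alpha-\beta}\one_{\{t<|z|<1\}}=
\begin{cases}
t^\beta|z|^{\alpha-\beta}\one_{\{|z|<1\}}-t^\alpha|Z|^{\alpha-\beta}\one_{\{|Z|<1\}},&\alpha\ge\beta,\\
t^\alpha|Z|^{\alpha-\beta}\one_{\{|Z|>1\}}-t^\beta|z|^{\alpha-\beta}\one_{\{|z|>1\}},&\alpha<\beta .
\end{cases}
\]
Each of these is the difference of an inner and an outer term. Note that multiplication by an element of $\cI$ does not lower the order of outer terms.

(b) Only $f=h(z/t)$ needs an argument. By the expansion of $h$ at $\infty$, the function $\one_{B^c}f$ is approximated to every order by inner terms. On $B$ we apply (a) to $\omega^nf$. We are left with integrals of the form
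\[
\int_Bh(z/t)\ud z=t^n\int_{|Z|<1/t}h(Z)\ud Z,
\]
and these are expanded by integrating the expansion of $h$.

(c) We already know that $\cG\cI\subset\cI$. Let $f=h(z/t)$. As in (b), $\cG(\one_{B^c}f)$ gives only inner terms. For $x$ in the region $\{|z|\ge2\}$, the kernel $G(|x-x'|^2)$ is smooth in $z'\in B$, uniformly in $x$. By (a) and (b), with $x$ as a parameter, $\cG(\one_Bf)$ gives only inner terms in this region.

By \eqref{GI}, (a) and (b), it remains to treat $I(\one_Bh(\cdot/t))$ on $2B$ for $h\in\cO$. Write $h=h'+h''$, where $h'$ is the sum of the monomials in the expansion of $h$ with exponents $-\beta>-2\sigma$. Then $h'(z/t)$ is a finite sum of monomials in $z$ multiplied by $t^\beta(\log t)^j$. By Lemma \ref{pot}(i) it gives inner terms. The function $h''$ satisfies the hypotheses of Lemma \ref{pot}. By the homogeneity of $H$,
\[
I\big(\one_Bh''(\tfrac\cdot t)\big)(z)=\int_BG(|z'|^2)\,h''(\tfrac{z'}t)\ud z'+t^{2\sigma}(\tilde Ih'')(z/t)-\tilde I\big(\one_{B^c}h''(\tfrac\cdot t)\big)(z).
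\]
The first term has a scalar expansion, by the substitution used in (b). The second is an outer term of order $2\sigma$, by Lemma \ref{pot}(ii). In the third we insert the expansion of $h''$ at $\infty$ and obtain inner terms.

(d) Let $g\in\cI$ and $u=\cL^{-1}g$. Then $u\in L^q$ for all $q<\infty$, so $\cG u$ is bounded. Also $u-g-\nu\cG u$ is smooth. Thus $u$ has the required logarithmic bound, and near $0$ it is a finite sum of monomials plus $O(1)$. By \eqref{GI} and Lemma \ref{pot}(i), an error $O(|z|^N)$ in such a formula improves to $O(|z|^{N+\sigma})$. Hence $u\in\cI$.

For an outer term $f$ we write
\[
\cL^{-1}f=f+\cL^{-1}\big(\nu\cG f+\varepsilon\bar f-\Pi f\big).
\]
By (a)--(c), the expression in parentheses lies in $\cP$, and the order of its outer terms exceeds that of $f$ by at least $2\sigma$. After finitely many repetitions the remaining outer terms are $O(t^N)$. Since $\cL^{-1}$ is bounded on $L^q$, this proves (d).
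\end{proof}

\begin{prop}\label{exp}
There are a locally finite set $\Gamma\subset(0,\infty)$ and polynomials $p_\gamma(a,T)$ in $T$, with coefficients bounded and holomorphic in $U$, such that for every $N$
\[
\sup_{a\in U}\Big|\Phi(a,T)-\sum_{\gamma\in\Gamma,\ \gamma\le N}p_\gamma(a,T)e^{-\gamma T}\Big|=O(e^{-NT})\quad\text{as }T\to+\infty .
\]
\end{prop}

\begin{proof}
We have $k=h(z/t)$ with $h(Z)=\kappa(a,Z/|Z|^2)$, and $h\in\cO$ by Taylor's formula. Iterate \eqref{fix}, starting from $w_0=0$. The iterates $w_j$ stay in an $L^\infty$ ball of radius $Ct^c$, on which the right side of \eqref{fix} has Lipschitz constant $O(t^c)$. Hence $\|w-w_j\|_\infty=O(t^{c(j+1)})$.

Suppose $w_j\in\cP$. Replacing $\cN$ by a Taylor polynomial of high degree shows that $\cN(w_j)\in\cP$. Then $w_{j+1}\in\cP$ by Lemma \ref{calc}. Therefore $w\in\cP$, and $\Phi$ has a scalar expansion which is uniform in $a$. Its coefficients are uniquely determined, one after another, as uniform limits of bounded holomorphic functions of $a$. The exponent $0$ does not occur, since $\Phi\to0$.
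\end{proof}

\section{Zero sets of quasianalytic functions}\label{sec3}

The methods of this section are adapted from known ones. Lemma \ref{PL} is Ilyashenko's argument \cite{Il}. Lemma \ref{cells} follows \L ojasiewicz's treatment of semianalytic sets (see \cite{BM}). In a bubbling problem, the same scheme of dividing by the leading monomial in $T$ and applying Weierstrass preparation appears in \cite{Tree}. The induction in Proposition \ref{fib} goes back to Gabrielov \cite{Ga}, Khovanskii \cite{Kh} and Moussu--Roche \cite{MR}; compare \cite{HA}. We give the proofs for the class of functions that we need.

\subsection{A class of germs}

\begin{lem}\label{PL}
Let $F$ be holomorphic on $\Omega_A(R)$, with $|F|\le1$ there and $|F(T)|\le C_Ne^{-NT}$ for real $T$.
\begin{itemize}
\item[(i)] If $1<A'<A$, then $|F|\le Ce^{-(N-1)\re T}$ on $\Omega_{A'}(R)$, where $C$ depends only on $N,C_N,A,A',R$.
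\item[(ii)] If the hypothesis holds for every $N$, then $F\equiv0$.
\end{itemize}
\end{lem}

\begin{proof}
Choose $b\in(1/A,1/A')$ and let $\psi(T)=T-T^b$. On the curved part of $\partial\Omega_A(R)$ we have $\re T\le|T|^{1/A}$, while $\re T^b\ge\cos(b\pi/2)|T|^b$. So $\re\psi\le C_0$ on the boundary for some $C_0$.

The function $Fe^{N\psi}$ has exponential type. It is bounded by $e^{NC_0}$ at the boundary and by $C_N$ on the real axis. The upper and lower halves of the domain lie in quadrants. By the Phragm\'en--Lindel\"of principle, $|Fe^{N\psi}|\le\max\{e^{NC_0},C_N\}$. This gives (i), because $|T|^b=o(\re T)$ in $\Omega_{A'}(R)$.

Since $Fe^{N\psi}$ is bounded, the same principle on the whole domain gives $|Fe^{N\psi}|\le e^{NC_0}$. Letting $N\to\infty$ at real $T$ with $\psi(T)>C_0$ proves (ii).
\end{proof}

\begin{defn}
Let $a_0\in\R^r$. A germ at $(a_0,\infty)$ belongs to $\cA$ if it has a representative $F$ with the following properties. For some complex ball $U$ centered at $a_0$ and some $A>1$ and $R>0$, the function $F$ is bounded and holomorphic on $U\times\Omega_A(R)$, and it is real for real arguments. For every $N$,
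\begin{equation}\label{class}
F(a,T)=\sum_{\gamma\in\Gamma,\ \gamma\le N}c_\gamma(a,T)e^{-\gamma T}+O(e^{-N\re T})\quad\text{uniformly on }U\times\Omega_A(R).
\end{equation}
Here $\Gamma\subset[0,\infty)$ is locally finite, and each $c_\gamma$ is holomorphic on $U\times\{|T|>R\}$ and bounded by a constant times a power of $|T|$.
\end{defn}

Apply Lemma \ref{PL}(i) to the remainders in Proposition \ref{exp}, which are bounded on $U\times\Omega_3(R)$ by Proposition \ref{cont}. We conclude that
\begin{equation}\label{inA}
\text{the components of $\Phi$ belong to $\cA$ at $(a,\infty)$ for every real $a\in U$.}
\end{equation}

The class $\cA$ is a ring containing the real analytic germs in $(a,1/T)$. By Cauchy's estimates on a smaller domain, it is closed under $\partial_{a_i}$ and $\partial_T$. Since $F$ is bounded, $c_0$ has no pole at $T=\infty$. So $F$ extends continuously by $F(a,\infty)=c_0(a,\infty)$.

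\begin{lem}\label{prep}
Let $F_1,\dots,F_l\in\cA$ be nonzero germs at $(0,\infty)$. If $r=0$, each of them has a constant nonzero sign for large real $T$. If $r\ge1$, then after a linear change of the variables $a=(a',a_r)$, each $F_i$ is, near $(0,\infty)$, the product of a function of constant nonzero sign and a monic polynomial in $a_r$. The coefficients of this polynomial are germs of class $\cA$ in $(a',T)$.
\end{lem}

\begin{proof}
Let $F$ be one of the germs. By Lemma \ref{PL}(ii), there is a least $\gamma$ with $c_\gamma\not\equiv0$. Let $T^j$ be the highest power occurring in the Laurent series of $c_\gamma$ at $T=\infty$. Then $\tilde F=e^{\gamma T}T^{-j}F$ belongs to $\cA$, and $\tilde F(\cdot,\infty)\not\equiv0$. This settles the case $r=0$.

If $r\ge1$, choose coordinates so that $\tilde F(0,a_r,\infty)\not\equiv0$ for all the germs at once. Take $\rho>0$ such that these functions have no zeros in $0<|a_r|\le\rho$. Let $\tilde c_0$ be the leading coefficient of $\tilde F$. For $|a_r|=\rho$, small $a'$ and large $R$, both $\tilde F$ and $\tilde c_0$ are bounded away from zero. The geometric series in $(\tilde F-\tilde c_0)/\tilde c_0$ then gives an expansion of the form \eqref{class} for $1/\tilde F$, uniformly on this circle. Hence the power sums of the zeros of $\tilde F$ in $|a_r|<\rho$,
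\[
\frac1{2\pi i}\oint_{|a_r|=\rho}a_r^h\,\frac{\partial_{a_r}\tilde F}{\tilde F}\ud a_r,\qquad h=0,1,2,\dots,
\]
belong to $\cA$. By Newton's identities, so do the coefficients of the monic polynomial $P$ with these zeros. The quotient $\tilde F/P$ is holomorphic and has no zeros. It is real for real arguments, so its sign there is constant.
\end{proof}

\subsection{Decomposition into cells}

Let $\mathcal M=\R^r\times(0,\infty)$ and $\overline{\mathcal M}=\R^r\times(0,\infty]$. A function on an open set $W\subset\overline{\mathcal M}$ is \emph{admissible} if it is real analytic on $W\cap\mathcal M$ and belongs to $\cA$ at every point of $W$ with $T=\infty$.

\begin{defn}
A set $X\subset\mathcal M$ is \emph{tame} if its closure in $\overline{\mathcal M}$ is compact and, near each point of $\overline{\mathcal M}$, it is a Boolean combination of finitely many sets $\{f>0\}$ with $f$ admissible. A \emph{cell} is a connected set of the form
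\[
C=\{x\in W\cap\mathcal M:\ f_1=\dots=f_e=0,\ g_1>0,\dots,g_l>0\},
\]
where $\overline C$ is a compact subset of the open set $W\subset\overline{\mathcal M}$, the $f_i$ and $g_i$ are admissible on $W$, and $\mathrm df_1,\dots,\mathrm df_e$ are independent on $C$.
\end{defn}

A cell is tame, and it is a real analytic manifold. We may always include $1/T$ among the $g_i$.

\begin{lem}\label{cells}
Every tame set is a finite union of cells.
\end{lem}

\begin{proof}
By compactness it suffices to prove a local statement. Given finitely many admissible germs at a point, there are arbitrarily small neighborhoods $V$ of the point such that $V\cap\mathcal M$ is a finite union of cells, on each of which every germ has constant sign ($+$, $-$ or $0$).

We prove this at $(0,\infty)$ by induction on $r$. At a finite point the proof is the same, with $T$ as one more variable and the classical preparation theorem in place of Lemma \ref{prep}. The case $r=0$ is contained in Lemma \ref{prep}.

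For $r\ge1$, the same lemma allows us to replace the germs by monic polynomials in $a_r$. Add to this family the polynomials $a_r\pm\epsilon$, with $\epsilon$ small, and all derivatives with respect to $a_r$. By the cylindrical decomposition theorem \cite[Chapter 5]{BPR}, there are finitely many polynomials in the coefficients of the family with the following property. Over any connected set on which they have constant signs, the real roots of the family are given by finitely many disjoint continuous graphs. Each member of the family has constant sign on each graph and on each band between consecutive graphs.

Apply the induction hypothesis to these polynomials in the coefficients, and let $C'$ be one of the resulting cells. The graphs and bands over $C'$ that lie in $|a_r|<\epsilon$ are connected. By Thom's lemma \cite[Chapter 5]{BPR}, a band is cut out of $C'\times\R$ by the strict signs of the members of the family. On a graph, some member $P$ vanishes while none of $P',P'',\dots,P^{(\deg P)}$ does. By Thom's lemma again, the graph is cut out by $P=0$ and the strict signs of these derivatives. As $P'\ne0$, the differential $\mathrm dP$ is independent of those of the equations of $C'$. So the graphs and bands are cells.
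\end{proof}

\subsection{Uniform bounds for the fibers}

\begin{prop}\label{fib}
Let $X$ be tame, and let $\pi:\mathcal M\to\R^j$ be the projection onto $j$ of the coordinates $a_1,\dots,a_r$. Then
\[
\sup_{c\in\R^j}b_0\big(X\cap\pi^{-1}(c)\big)<\infty .
\]
\end{prop}

\begin{proof}
We use induction on $j$ and, for fixed $j$, on the largest dimension of a cell in $X$. The case $j=0$ follows from Lemma \ref{cells}. Since $b_0$ is subadditive under finite unions, we may assume that $X=C$ is a cell, of dimension $D\ge1$. A tame set which is a proper analytic subset of $C$ consists of cells of smaller dimension, so the induction hypothesis applies to it.

Let $\rho$ be the maximal rank of $\pi|_C$. Choose $\rho$ of the $j$ coordinates whose differentials are independent at some point of $C$, and let $\pi'$ be the projection onto them. The set where $\pi'|_C$ has rank less than $\rho$ is a proper analytic subset of $C$. It is tame, being defined by minors of admissible functions. We remove it and decompose the rest into cells, among which those of dimension $D$ are open in $C$. Thus we may assume that $\pi$ and $\pi'$ both have rank $\rho$ everywhere on $C$.

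\medskip
\noindent\emph{Case 1: $\rho<j$.} The map $\pi$ is locally constant on the fibers of $\pi'|_C$. So each fiber of $\pi|_C$ is a union of components of a fiber of $\pi'|_C$, and we use the induction on $j$.

\medskip
\noindent\emph{Case 2: $\rho=j=D$.} The fibers in $C$ of the first $j-1$ of the coordinates are one-dimensional manifolds, and the last coordinate has no critical point on them. It is therefore injective on each of their components. So the number of points in a fiber of $\pi|_C$ is at most the number of these components, which is bounded by the induction on $j$.

\medskip
\noindent\emph{Case 3: $\rho=j<D$.} The product $g=g_1\cdots g_l$, which includes the factor $1/T$, is positive on $C$ and vanishes on $\overline C\setminus C$. For large $L$ the same is true of $g\cdot(L+a_i)$, $1\le i\le r$, and of $g\cdot(L+1/T)$. The fibers have positive dimension, so one of these functions or $g$ itself is nonconstant on some component of some fiber. Call that function $\hat g$.

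Let $C_1$ be the set of critical points of $\hat g$ along the fibers of $\pi|_C$. It is tame, and it is a proper analytic subset of $C$. The sets $\{\hat g\ge\epsilon\}\cap C$ are compact for $\epsilon>0$. Hence $\hat g$ attains a maximum on every component of every fiber, and each such component meets $C_1$. Therefore
\[
b_0\big(C\cap\pi^{-1}(c)\big)\le b_0\big(C_1\cap\pi^{-1}(c)\big),
\]
and we conclude by the induction on the dimension.
\end{proof}

\section{Global analysis on the sphere}\label{sec4}

\subsection{Blow up at one point}

\begin{prop}\label{one}
Assume \eqref{range}. Let $K_i\to K$ in $C^2(\Sn)$ with $K>0$, and let $v_i\in\cS(K_i)$. After passing to a subsequence, one of the following holds:
\begin{itemize}
\item[(i)] $v_i$ converges uniformly to an element of $\cS(K)$;
\item[(ii)] there are M\"obius maps $\varphi_i$, leaving every compact subset of the M\"obius group, such that $\varphi_i^*v_i$ converges uniformly to a constant, which is positive if $m>0$.
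\end{itemize}
\end{prop}

\begin{proof}
If the $v_i$ are bounded above, they are equicontinuous by \eqref{int}. Also, by \eqref{int}, $\max v_i$ is bounded below, by a positive constant if $m>0$. A subsequence therefore converges to a solution of \eqref{int}, which is positive if $m>0$. So we may assume that $v_i(\xi_i)=\max v_i\to\infty$ and $\xi_i\to\xi_0$.

Let $m>0$. We use \cite[Theorem 1.7]{JLX}, after multiplying $K_i$ and $v_i$ by constants so that $K_i(\xi_i)=1$. That theorem gives (ii) for a blowing up sequence if the $K_i$ are bounded in $C^{1,1}$, are bounded below by a positive constant, and satisfy the flatness condition $(*)'_\beta$ for some $\beta\in(n-2\sigma,n)$. For $1<\beta<2$, this condition only asks for a uniform $C^{1,\beta-1}$ bound. By \eqref{range} we can take $\beta\in(\max\{1,n-2\sigma\},2)$.

Let $m=0$. Choose rotations $R_i$ taking the south pole to $\xi_i$, and put $\varphi_i=R_i\delta_{T_i}$ with $T_i=v_i(\xi_i)$. In the coordinate $y$, the functions $u_i=\varphi_i^*v_i+\log\frac2{1+|y|^2}$ satisfy $u_i\le u_i(0)=\log2$ and
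\[
u_i(y)-u_i(0)=2\int_{\R^n}\log\frac{|y'|}{|y-y'|}\,\varrho_i(y')\ud y',\qquad\varrho_i=\frac{(K_i\circ\varphi_i)\,e^{nu_i}}{|\Sn|},
\]
where $|\Sn|$ is the unnormalized volume. The $\varrho_i$ are uniformly bounded and have integral one. So $\nabla u_i$ is uniformly bounded, and a subsequence of $u_i$ converges locally uniformly to some $u$. The kernel tends to zero as $y'\to\infty$. Hence $u$ is a $C^1$ solution of the same equation with the integrable density $\varrho=K(\xi_0)e^{nu}/|\Sn|$.

By the classification theorem of Xu \cite{Xu} (Chen--Li \cite{CL} for $n=2$), every such solution has the form
\[
u=\log\frac{2\mu}{\mu^2+|y-y_0|^2}-\frac1n\log K(\xi_0),\qquad\mu>0,\ y_0\in\R^n .
\]
After composing $\varphi_i$ with a fixed M\"obius map, $\varphi_i^*v_i$ therefore converges to a constant locally uniformly away from one point, and $f_i=(K_i\circ\varphi_i)e^{n\varphi_i^*v_i}\to1$ almost everywhere. Since $\int f_i\ud x=1$, we get $f_i\to1$ in $L^1$.

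By \eqref{int}, $\varphi_i^*v_i=c_i+\cG(f_i-1)$, and the constants $c_i$ converge. Jensen's inequality for the probability measure $|f_i-1|\ud x/\|f_i-1\|_1$ shows that $\exp(2n|\cG(f_i-1)|)$ is bounded in $L^1$ for large $i$. So $f_i$ is bounded in $L^2$, and $f_i\to1$ in $L^{3/2}$. Consequently $\cG(f_i-1)\to0$ uniformly, which is (ii).
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\cZ=\cZ_{\R^d}$. A \emph{chart} is a tame set $X$, which has $\lambda$ among its coordinates $a$, together with a continuous map $X\to\cZ$ that preserves $\lambda$. We first cover $\cZ$ by the images of finitely many charts.

\medskip
Step 1. \emph{Charts at infinity.} For $(\lambda_0,\xi_0)\in\Lambda\times\Sn$, take $U$, $R$ and $\Phi$ from Section \ref{sec2}. Let $U'$ be the real ball concentric with $U$ and of half its radius. By \eqref{inA} and Proposition \ref{cont}, the set
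\[
X=\{(a,T):\ a=(\lambda,\xi)\in U',\ \lambda\in\Lambda,\ T>R+1,\ \Phi(a,T)=0\}
\]
is tame. Lemma \ref{red} and \eqref{vw} make it a chart. We fix finitely many of these charts whose sets $U'$ cover $\Lambda\times\Sn$.

\medskip
Step 2. \emph{The rest of $\cZ$ is relatively compact.} Suppose not. Then there is a sequence $(\lambda_i,v_i)\in\cZ$ outside the images of these charts, with $\lambda_i$ convergent, for which Proposition \ref{one}(ii) holds.

For $b\in\R^{n+1}$, let $\psi_b$ be the time one map of the gradient flow of $x\mapsto b\cdot x$. The continuous maps
\[
b\mapsto\int_{\Sn}x\,(\varphi_i\psi_b)^*v_i\ud x
\]
converge locally uniformly to the corresponding map for a constant function, which has a nondegenerate zero at $b=0$. By the Brouwer degree they have zeros $b_i\to0$. Replacing $\varphi_i$ by $\varphi_i\psi_{b_i}$, we may assume that $\Pi\varphi_i^*v_i=0$.

Write $\varphi_i=O_i\delta_{T_i}O_i'$ with $O_i,O_i'$ orthogonal and $T_i\to\infty$. Let $\xi_i$ be the image of the south pole under $O_i$. Along a subsequence, $(\lambda_i,\xi_i)$ lies in one of the sets $U'$. The map $R_{\xi_i}^{-1}O_i$ fixes the poles and so commutes with $\delta_{T_i}$. Composing $\varphi_i$ on the right with an orthogonal map, we may thus take $\varphi_i=R_{\xi_i}\delta_{T_i}$.

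The functions $w_i$ defined by \eqref{vw} satisfy $\Pi w_i=0$ and solve \eqref{mod}. Along a subsequence they converge uniformly to a constant $w_\infty$, with $w_\infty>-1$ if $m>0$. By \eqref{kbound}, $(1-\varepsilon)w_\infty=\cN(w_\infty)-1$, so $w_\infty=0$. For large $i$, the function $w_i$ is therefore the solution given by Lemma \ref{red}, and $\Phi(\lambda_i,\xi_i,T_i)=0$. So $(\lambda_i,v_i)$ lies in the image of a chart, a contradiction.

\medskip
Step 3. \emph{Finite charts.} Near a point of $\cZ$, equation \eqref{int} is real analytic in $(\lambda,v)\in\R^d\times C^0(\Sn)$. Its linearization in $v$ is a compact perturbation of the identity. By the Lyapunov--Schmidt reduction, a neighborhood of the point in $\cZ$ is the continuous image of a bounded set of pairs $(\lambda,b)$, with $\lambda\in\Lambda$ and $b$ in the finite dimensional kernel. This set is defined by finitely many equations and inequalities that are analytic near its closure. Its product with the interval $1<T<2$ is a chart. By Step 2, finitely many such charts cover what Step 1 left uncovered.

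\medskip
Step 4. \emph{Counting.} Every affine subspace can be written as $E=\{\lambda:Q\lambda=q\}$, where the $d\times d$ matrix $Q$ and the vector $q$ have entries in $[-1,1]$. For each of our finitely many charts $X$, the set
\[
\{(Q,q,a,T):\ (a,T)\in X,\ Q\lambda=q,\ |Q_{ij}|\le1,\ |q_i|\le1\}
\]
is tame. By Proposition \ref{fib}, applied to the projection onto $(Q,q)$, the number $b_0(X\cap\{\lambda\in E\})$ is bounded independently of $E$. The set $\cZ_E$ is the union of the continuous images of the sets $X\cap\{\lambda\in E\}$. Adding the bounds gives $N$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
Apply Theorem \ref{main} with $\Lambda$ a point. An isolated solution is a component, and a nondegenerate solution is isolated. If all the finitely many components are compact, then so is $\cS(K)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
The restrictions to $\Sn$ of polynomials of degree at most $\ell$ form a finite dimensional space. Its subset $\Lambda=\{K:1\le K\le A\text{ on }\Sn\}$ is compact and convex, and it is semialgebraic by the Tarski--Seidenberg theorem. Taking $E=\{K_0\}$ in Theorem \ref{main} gives (i). For (ii) we may assume $K_0\ne K_1$. Let $E$ be the line through them. The projection of $\cZ_E$ to $E$ is a union of at most $N$ connected sets, and so is its intersection with the segment from $K_0$ to $K_1$.
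\end{proof}

\end{document}
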